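\documentclass[a4paper,11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\setlist[enumerate,1]{label={\upshape(\roman*)}}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}^2}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\PH}{\mathrm{PH}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hM}{\widehat{M}}
\newcommand{\hh}{\hat{h}}

\newtheorem*{informal}{Informal Statement}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{quest}{Question}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[teo]{Remark}

\title[Global stability of collapsed Anosov flows]{Global stability of collapsed Anosov flows and the signs of Dehn twists}
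\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Barthelm\'e, Fenley and Potrie proved that the flow and the self orbit equivalence class of a collapsed Anosov flow are constant along paths of partially hyperbolic diffeomorphisms. They asked whether the way center curves merge is constant too. We settle this for every orientation preserving mapping class on the unit tangent bundle of a hyperbolic surface. If a power of the class is a product of disjoint Dehn twists of one sign, their theorem improves to global stability: all the corresponding collapsed Anosov flows are dynamically coherent, plaque expansive and leaf conjugate. For every other class, the merging changes inside a connected component. For twists of both signs, we build a path from a stably coherent diffeomorphism to one that stably has no center foliation. In particular, dynamical coherence is not a closed property in dimension $3$.
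\end{abstract}

\maketitle

\section{Introduction}

By the work of Hirsch, Pugh and Shub \cite{HPS}, a plaque expansive center foliation survives small perturbations, up to leaf conjugacy. In several settings it survives arbitrarily long deformations, provided that they remain partially hyperbolic. This \emph{global stability} was established by Fisher, Potrie and Sambarino \cite{FPS} for deformations of linear Anosov maps, and by Martinchich \cite{Mar} for discretized Anosov flows. Martinchich asked whether it always holds \cite[Question 1]{Mar}.

In dimension $3$, the natural framework for this problem is that of \emph{collapsed Anosov flows}, introduced by Barthelm\'e, Fenley and Potrie \cite{BFP}. These are the partially hyperbolic diffeomorphisms obtained from a self orbit equivalence of an Anosov flow by letting some orbits merge. The main result of \cite{BFP} is that they include the examples of \cite{BGP,BGHP}, and that those with a given flow and a given self orbit equivalence class form an open and closed set. Fenley and Potrie \cite{FP} have since shown that every chain transitive partially hyperbolic diffeomorphism is of this kind when the fundamental group grows exponentially. Under orientability assumptions, every self orbit equivalence occurs \cite[Appendix B]{BM}.

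These results identify the \emph{space} of center leaves, but they do not say which leaves merge, so they give no leaf conjugacy. Question 2 of \cite{BFP} asks whether the merging is constant on connected components. As a first step, its authors propose to show that dynamical incoherence is constant on components. They point to maps of Seifert manifolds that act on the base by Dehn twists as an open case. When the action on the base is pseudo-Anosov, incoherence was already known \cite{BGHP,BFFP}.

We determine exactly when the theorem of \cite{BFP} can be improved in this way on unit tangent bundles.

\begin{informal}
The collapsed Anosov flows over the geodesic flow that induce a given mapping class are globally stable if and only if a power of that class is a product of disjoint Dehn twists, all of the same sign. When both signs occur, one connected component contains both stably coherent and stably incoherent diffeomorphisms.
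\end{informal}

Thus the improvement holds for a Dehn twist, while the two questions above have negative answers in general. In the incoherent examples of \cite{HHU,BGHP}, the cause of incoherence is an invariant torus or the homotopy class. Here incoherence is produced by a surgery in an arbitrarily thin tube around one closed center curve.

\section{Collapsed Anosov flows on unit tangent bundles}

\subsection{Definitions}
We write $\PH(M)$ for the set of $C^1$ diffeomorphisms of a closed $3$-manifold $M$ that have a dominated splitting $E^s\oplus E^c\oplus E^u$ into line bundles, with $E^s$ uniformly contracted and $E^u$ uniformly expanded. A \emph{center curve} is an immersed curve tangent to $E^c$. The map is \emph{dynamically coherent} if $E^{cs}$ and $E^{cu}$ are tangent to invariant foliations. A center foliation is \emph{plaque expansive} if, for some $\delta>0$, two $\delta$-pseudo-orbits that jump inside center plaques and stay $\delta$-close must lie in common plaques. A \emph{leaf conjugacy} is a homeomorphism that matches two center foliations and the actions on their leaves.

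Following \cite[Definition 2.10]{BFP}, a map $f\in\PH(M)$ is a \emph{strong collapsed Anosov flow} over an Anosov flow $\phi_t$ if $f\circ h=h\circ\beta$, where $\beta$ is a self orbit equivalence of $\phi_t$ and the \emph{collapsing map} $h$ has the following properties. It is continuous and homotopic to the identity, it immerses orbits as center curves, and it sends weak stable and weak unstable leaves to surfaces tangent to $E^{cs}$ and $E^{cu}$, without folding them. The \emph{branching locus} is the set of pairs of distinct lifted orbits whose images meet in the universal cover.

Except in \S\ref{s.surgery}, $M$ is the unit tangent bundle of a closed oriented hyperbolic surface $\Sigma$, and $\phi_t$ is the geodesic flow. For an orientation preserving mapping class $A$ of $\Sigma$, let $\cC(A)$ be the set of strong collapsed Anosov flows over $\phi_t$ that induce $A$ on $\pi_1(\Sigma)$. Changing the hyperbolic metric changes the flow by an orbit equivalence homotopic to the identity, so $\cC(A)$ does not depend on the metric.

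A diffeomorphism $k$ of $M$ is \emph{transverse} if $Dk(E^u_\phi)$ is transverse to the weak stable bundle of $\phi_t$ and $Dk^{-1}(E^s_\phi)$ is transverse to the weak unstable bundle. Every $A$ is induced by a transverse diffeomorphism \cite{BGHP}. We use the following results of \cite{BFP}.

\begin{teo}[\cite{BFP}]\label{t.BFP}\leavevmode
\begin{enumerate}[label={\upshape(\alph*)}]
\item The set $\cC(A)$ is open and closed in $\PH(M)$. For $f\in\cC(A)$, the images of the weak leaves form invariant branching foliations, and $h$ identifies the weak leaf spaces and the orbit space with the center stable, center unstable and center leaf spaces \textup{(Theorems B and C)}.
\item If $k$ is transverse and induces $A$, then $\phi_t\circ k\circ\phi_t\in\cC(A)$ for large $t$. Each of its complete center curves is the image of an orbit, and stays within $\delta(t)$ of an orbit, where $\delta(t)\to0$ \textup{(Theorem A, Proposition 10.1, Remark 10.8)}.
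\item If two center leaves in a lifted center stable leaf meet at a point, they share the forward ray from that point. In center unstable leaves the same holds for backward rays \textup{(Theorem D, Lemma 10.5)}.
\end{enumerate}
\end{teo}

A component of $\cC(A)$ that contains the maps in (b), for some $k$, will be called \emph{standard}.

\subsection{Results}
A \emph{multitwist} is a product, possibly empty, of nonzero powers of Dehn twists about disjoint, pairwise non-isotopic, essential curves.

\begin{defi}
The class $A$ is \emph{one-sided} if a positive power of $A$ is a multitwist whose exponents all have the same sign. It is \emph{mixed} if a positive power is a multitwist with exponents of both signs.
\end{defi}

By the Nielsen--Thurston classification \cite{FM}, every other class has a power that is pseudo-Anosov on a subsurface.

\begin{thmintro}\label{t.A}
The following are equivalent.
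\begin{enumerate}
\item The class $A$ is one-sided.
\item For every $f\in\cC(A)$ the collapsing map is a homeomorphism and the center foliation is plaque expansive. Any two elements of $\cC(A)$ are leaf conjugate.
\item Every $f\in\cC(A)$ is dynamically coherent.
\item The branching locus is constant on each connected component of $\cC(A)$.
\end{enumerate}
\end{thmintro}

No recurrence is assumed. When (iv) fails, it fails for every choice of collapsing maps. The main part of the proof is the following construction.

\begin{thmintro}\label{t.B}
If $A$ is mixed, there is a path $(f_\mu)_{\mu\in[0,1]}$ of smooth diffeomorphisms in a standard component of $\cC(A)$ such that:
\begin{enumerate}
\item $f_0$ is dynamically coherent and plaque expansive, and its center bundle is uniquely integrable;
\item for every diffeomorphism $C^1$-close to $f_1$, no foliation is tangent to the center bundle.
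\end{enumerate}
In this component the dynamically coherent maps form an open set that is not closed.
\end{thmintro}

Mixed classes exist in every genus at least $2$. So Theorem \ref{t.B} answers \cite[Question 2]{BFP}, the first step proposed after it, and \cite[Question 1]{Mar}, all in the negative.

The positive half of Theorem \ref{t.A} extends to Seifert manifolds (Remark \ref{r.seifert}), and the surgery (Proposition \ref{p.surgery}) is stated for any $3$-manifold. However, we obtain the full characterization only for unit tangent bundles, and we do not claim that $f_1$ is transitive.

\begin{quest}
For a general Anosov flow, which self orbit equivalence classes are globally stable? Can the path in Theorem \ref{t.B} be volume preserving?
\end{quest}

\subsection{Organization of the paper}
In \S\ref{s.circle} we describe merging in terms of the circle at infinity. In \S\ref{s.twists} we give a criterion for coherence and apply it to one-sided classes. The surgery occupies \S\ref{s.surgery}, which is independent of the rest. Theorem \ref{t.B} is proved in \S\ref{s.mixed} and Theorem \ref{t.A} in \S\ref{s.pA}.

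\section{Center curves and the circle at infinity}\label{s.circle}

\subsection{The leaves through a point}
Let $f\in\cC(A)$. We work in the cover $\hM=T^1\HH$, where an orbit is a pair $(\xi,\eta)$ of distinct points of $S^1=\partial\HH$, namely its backward and forward endpoints. A sequence of vectors is said to converge to a point of $S^1$ if their base points do.

Let $\hh$ be the lift of $h$ at bounded distance from the identity. Denote by $V_\xi$ the image of the weak unstable leaf with backward endpoint $\xi$, and by $L_\eta$ the image of the weak stable leaf with forward endpoint $\eta$. Each lift $F$ of an iterate $f^n$ is semiconjugate by $\hh$ to a lift of $\beta^n$. On base points, both are at bounded distance from a lift of a representative of $A^n$. So both extend to $S^1$ by the same homeomorphism $\partial F$, which gives the action on orbits and on leaves.

\begin{lemma}\label{l.arcs}
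The map $\hh$ is injective on each orbit. The orbits whose images contain a given $p\in\hM$ form a product $I^-(p)\times I^+(p)$ of disjoint compact arcs, possibly reduced to points.

The arc $I^-$ is constant along unstable leaves. If $J$ is a stable segment with $p$ in its interior, then $\bigcup_{q\in J}I^-(q)$ is a neighborhood of $I^-(p)$, and it decreases to $I^-(p)$ as $J$ shrinks. The symmetric statements hold for $I^+$.
\end{lemma}

\begin{proof}
In the universal cover both leaf spaces are lines that cover $S^1$. Since leaves do not cross, those through a point form a compact interval. By Theorem \ref{t.BFP}(a), a center stable and a center unstable leaf meet exactly when the corresponding weak leaves do, and they meet along an embedded line, the image of the common orbit. Each interval is therefore shorter than a full turn, and the first two assertions follow. The others hold because the leaves $V_\xi$ vary continuously, are saturated by unstable leaves, and are transverse to $E^s$.
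\end{proof}

In particular, $h$ is a homeomorphism if and only if all the arcs $I^\pm(p)$ are points. Call an invariant compact arc \emph{attracting} if it has a neighborhood whose forward iterates shrink to it, and \emph{repelling} if it is attracting for the inverse map. Applying Lemma \ref{l.arcs} to the iterates of a short stable or unstable segment gives the following.

\begin{lemma}\label{l.fixed}
If a lift $F$ of a positive iterate of $f$ fixes $p$, then $I^-(p)$ is attracting and $I^+(p)$ is repelling for $\partial F$.\qed
\end{lemma}

\subsection{Curves tangent to the center bundle}

\begin{lemma}\label{l.all}
Let $f$ lie in a standard component. Then every complete center curve is the image of an orbit. If some foliation is tangent to $E^c$, then $h$ is a homeomorphism and $E^c$ is uniquely integrable.
\end{lemma}

\begin{proof}
The first assertion is equivalent to the following property:
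\begin{itemize}
\item[$(*)$] every complete, positively oriented center curve in $\hM$ has two distinct endpoints in $S^1$, and it is determined by this ordered pair.
\end{itemize}
By Theorem \ref{t.BFP}(b), it is enough to show that $(*)$ is open and closed.

We use \cite[Theorem 6.8]{HPS}, in the uniform version of \cite[Theorem 4.1]{BFP} (see also \cite{Mar}). Given $\delta>0$, every element of $\PH(M)$ has a neighborhood with the following property. For $g,g'$ in it, each $g'$-invariant family of complete center curves has a continuation, made of center curves of $g$ that are $\delta$-close to the original ones as parametrized curves. On the continuation, $g$ acts as $g'$ does, up to a displacement of $\delta$ along the curves.

Suppose that $g$ satisfies $(*)$, and apply this to the family of all center curves of $g'$. These then have two distinct endpoints. If two of them, $c_1$ and $c_2$, have the same endpoints, their continuations coincide. So all the iterates of $c_1$ and $c_2$ are $2\delta$-close, and $g'$ sends corresponding points to nearly corresponding points. For small $\delta$, each point of $c_1$ is joined to $c_2$ by a short unstable segment followed by a short stable one, and these segments remain short under all iterates. They are therefore trivial, and $c_1=c_2$. So $g'$ satisfies $(*)$.

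Now let a foliation be tangent to $E^c$. Its leaf through $p\in\hM$ is the image of a unique orbit. Let $j(p)$ be the point of that orbit with $\hh(j(p))=p$. The map $j$ is equivariant. Its graph is closed, because leaves and images of orbits both vary continuously on compact sets. So $j$ descends to a continuous right inverse of $h$, which is surjective by invariance of domain. Hence $h$ is a homeomorphism. Every center arc extends to a complete curve, so it lies in a leaf.
\end{proof}

\section{Multitwists}\label{s.twists}

In this section $A$ is a multitwist along a geodesic multicurve $\Gamma$, and $f\in\cC(A)$.

\subsection{Distinguished lifts}
The lines that cover $\Gamma$ cut $\HH$ into \emph{pieces}. The limit set $\Lambda_P$ of a piece $P$ is perfect, and its complementary arcs, the \emph{gaps}, correspond to the boundary lines of $P$. Let $K_P\subset\hM$ be the union of the orbits with both endpoints in $\Lambda_P$. The stabilizer of $P$ in $\pi_1(\Sigma)$ acts cocompactly on $K_P$.

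A representative of $A$ supported near $\Gamma$ has a lift that is the identity on $P$ away from its boundary. Let $f_P$, $\beta_P$ and $A_P=\partial f_P$ be the corresponding lifts and boundary map. They commute with the stabilizer of $P$, and $A_P$ fixes $\Lambda_P$ pointwise. If $P$ and $P'$ are adjacent, then
\begin{equation}\label{e.adjacent}
\beta_P=\gamma\circ\beta_{P'},
\end{equation}
where $\gamma\in\pi_1(\Sigma)$ is a nontrivial translation along their common line that commutes with both lifts. The map $A_{P'}$ has fixed points in the corresponding gap of $P$, accumulating on both of its ends. Therefore $A_P^n=\gamma^nA_{P'}^n$ moves every point of this gap from the repelling to the attracting fixed point of $\gamma$. The sign of the twist decides whether this motion is clockwise.

\begin{prop}\label{p.criterion}
If no $f_P$ has a fixed point in $\hh(K_P)$, then $h$ is a homeomorphism and the center foliation is plaque expansive. If some $f_P$ has a fixed point, then $h$ is not injective.
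\end{prop}

The second assertion follows from Lemma \ref{l.fixed}: no fixed point of $A_P$ is isolated, so an attracting arc cannot be a point. Until the end of the proof we assume the hypothesis of the first assertion.

\subsection{Motion along center leaves}

\begin{lemma}\label{l.forward}
There is $\tau_0>0$ such that, for every piece $P$ and every $v\in K_P$, we have $\beta_P(v)=\phi_{\tau(v)}(v)$ with $\tau(v)\geq\tau_0$.
\end{lemma}

\begin{proof}
The map $\beta_P$ preserves each orbit in $K_P$. This defines a continuous function $\tau$, which does not vanish by hypothesis. Suppose that it is negative on the orbit $(\xi,\eta)$. Take $\xi'\in\Lambda_P\setminus\{\xi\}$ close to $\xi$, and take $v$ on $(\xi,\eta)$ and $v'$ on $(\xi',\eta)$ whose images lie on the same stable leaf. Then $\beta_P^n(v)$ and $\beta_P^n(v')$ stay at bounded distance for $n\geq0$. But the first sequence converges to $\xi$ and the second stays on $(\xi',\eta)$, a contradiction.

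So $\tau>0$. The uniform bound follows from cocompactness, since there are finitely many pieces up to deck transformations.
\end{proof}

Call a point of some $\Lambda_P$ \emph{regular} if it is not an endpoint of a line covering $\Gamma$. Every open arc contains infinitely many regular points of some $\Lambda_P$.

\begin{lemma}\label{l.escape}
Let $\xi\in\Lambda_P$ and $\eta$ be distinct regular points. For $n\geq 0$, let $v_n$ lie on the orbit $\beta_P^{-n}(\xi,\eta)$, with $d(\beta_P^{-1}(v_n),v_{n+1})\leq\tau_0/4$. Then $v_n\to\xi$.
\end{lemma}

\begin{proof}
The geodesic $(\xi,\eta)$ visits finitely many pieces $P=P_0,\dots,P_k$. Write $\beta_{P_i}=\gamma_i\circ\beta_{P_{i+1}}$ as in \eqref{e.adjacent}, and set
\[
v^0_n=v_n,\qquad v^{i+1}_n=\gamma_i^n(v^i_n).
\]
Then $(v_n^i)_n$ is a $\tau_0/4$-pseudo-orbit of $\beta_{P_i}^{-1}$, and $v^i_n$ lies on $\beta_{P_i}^{-n}(\xi,\eta)$. These orbits converge to an orbit $o_i=(\xi_i,\eta_i)\subset K_{P_i}$. Here $\xi_0=\xi$ and $\eta_k=\eta$, while $\eta_i$ and $\xi_{i+1}$ are the repelling and attracting fixed points of $\gamma_i$. We have $\xi_i\neq\eta_i$ because $\xi$ and $\eta$ are regular and distinct lines have distinct endpoints.

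We prove that $v^i_n\to\xi_i$ by downward induction on $i$. Let $t_n\in\RR$ be the coordinate of the projection of the base point of $v^i_n$ to the geodesic $o_i$. We claim that $d(v^i_n,o_i)\to0$ along every subsequence on which $t_n$ is bounded below.

This is clear when $t_n$ is bounded. It is also clear when $i=k$, since all the orbits then end at $\eta$. So let $i<k$ and $t_n\to+\infty$. Use the upper half-plane with $\eta_i=\infty$ and $\xi_{i+1}=0$, so that $\gamma_i(z)=rz$ with $r<1$. Let $z_n$ be the base point of $v^i_n$, and let $x_n,y_n$ be its endpoints. Then $x_n$ is bounded, $|z_n|\to\infty$, and $r^ny_n\to\eta_{i+1}\neq0$. By the induction hypothesis, $r^nz_n\to0$. Hence
\[
|x_n|/|z_n|\to0\quad\text{and}\quad|y_n|/|z_n|\to\infty.
\]
After scaling by $1/|z_n|$, both the geodesic of $v_n^i$ and $o_i$ converge to the upward vertical axis, and the base point lies on the unit circle. This proves the claim.

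By the claim, Lemma \ref{l.forward} and the uniform continuity of $\beta_{P_i}^{-1}$, for every $R$ and all large $n$ we have
\[
t_n\geq-R\ \Longrightarrow\ t_{n+1}\leq t_n-\tau_0/2 .
\]
Moreover, $\beta_{P_i}^{-1}$ extends continuously to $S^1$ and fixes $\xi_i$. So, given $R'$, there is $R>R'$ such that $t_n<-R$ implies $t_{n+1}<-R'$. Together these give $t_n<-R'$ for all large $n$. Thus $v^i_n\to\xi_i$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.criterion}]
Suppose that $I^-(p)$ is not a point. It contains two regular points $\xi\neq\xi'$ of some $\Lambda_P$. After moving $p$ along its unstable leaf, we may assume that $I^+(p)$ contains a regular point $\eta$. Take $v$ on $(\xi,\eta)$ and $v'$ on $(\xi',\eta)$ with $\hh(v)=\hh(v')=p$. The vectors $\beta_P^{-n}(v)$ and $\beta_P^{-n}(v')$ have the same image, so they stay at bounded distance. By Lemma \ref{l.escape} they converge to $\xi$ and $\xi'$, a contradiction. The same argument for $f^{-1}$ and the reversed flow shows that $I^+(p)$ is a point. So $h$ is a homeomorphism.

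Next, consider two $\delta$-pseudo-orbits that jump in center plaques and stay $\delta$-close. Lift their points of index $0$ to nearby points $p_0,p_0'$. Suppose that these lie on different center unstable leaves. Choose regular points $\xi\neq\xi'$ of some $\Lambda_P$ such that $V_\xi$ and $V_{\xi'}$ pass between $p_0$ and $p_0'$. Choose a regular $\eta$ such that $L_\eta$ passes within $\delta$ of $p_0$. Lift both sequences to pseudo-orbits $(p_n)$ and $(p_n')$ of $f_P$.

For $n\geq0$, the leaves $f_P^{-n}(V_\xi)$ and $f_P^{-n}(V_{\xi'})$ pass between $p_{-n}$ and $p'_{-n}$. The leaf $f_P^{-n}(L_\eta)$ passes within $O(\delta)$ of $p_{-n}$, because $f^{-1}$ contracts unstable segments. So the images of both $\beta_P^{-n}(\xi,\eta)$ and $\beta_P^{-n}(\xi',\eta)$ pass within $O(\delta)$ of $p_{-n}$. As $\hh^{-1}$ is uniformly continuous, Lemma \ref{l.escape} applies when $\delta$ is small. It shows that $p_{-n}$ converges to both $\xi$ and $\xi'$, which is absurd.

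So $p_0$ and $p_0'$ share their center unstable leaf and, by symmetry, their center stable leaf. Being close, they lie in one center plaque.
\end{proof}

\subsection{Twists of one sign}

\begin{cor}\label{c.onesided}
If $A$ is one-sided, then statement \textup{(ii)} of Theorem \ref{t.A} holds.
\end{cor}

\begin{proof}
An iterate of $f$ has the same collapsing map, and $f$ is plaque expansive if an iterate is. So for the first assertion we may assume that $A$ is a multitwist of one sign. Then $A_P$ moves all the gaps in the same direction and fixes the rest of the circle. Such a map has no attracting arc. By Lemma \ref{l.fixed}, $f_P$ has no fixed point, and Proposition \ref{p.criterion} applies.

If $f=h\beta h^{-1}$ and $f'=h'\beta'h'^{-1}$ lie in $\cC(A)$, then $\beta$ and $\beta'$ act on orbits through the same boundary maps. So $h'\circ h^{-1}$ is a leaf conjugacy.
\end{proof}

\begin{remark}\label{r.seifert}
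The same proof works on a $q$-fold fiberwise cover of $T^1\Sigma$. One takes for $\hM$ the $q$-fold cover of $T^1\HH$, and replaces $f$ by $f^q$ so that $\beta_P$ preserves each orbit in $K_P$. Up to orbit equivalence, every topological Anosov flow on a Seifert manifold is finitely covered by such a flow \cite{Gh,Bru}. Hence every strong collapsed Anosov flow on a Seifert manifold with orientable base that acts on the base as a Dehn twist, or as any one-sided class, is dynamically coherent.
\end{remark}

\section{A surgery along a closed center curve}\label{s.surgery}

In this section $f$ is a smooth partially hyperbolic diffeomorphism of any closed $3$-manifold. Let $c$ be an embedded closed center curve with $f^m(c)=c$, such that $c,\dots,f^{m-1}(c)$ are disjoint. Assume that there are coordinates $(x,\theta,y)\in\RR\times\RR/\ell\ZZ\times\RR$ near $c=\{x=y=0\}$ in which $g=f^m$ is
\begin{equation}\label{e.linear}
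g(x,\theta,y)=(\lambda^{-1}x,\ \theta+1,\ \lambda y),\qquad\lambda>1.
\end{equation}
The surfaces $\{y=0\}$ and $\{x=0\}$ are tangent to $E^{cs}$ and $E^{cu}$, and $c$ cuts them into two stable and two unstable \emph{wings}. Put
\[
a=-\log_\lambda|x|,\qquad b=\log_\lambda|y|,\qquad d=a-b.
\]
The map $g$ adds $1$ to $a$ and $b$, and preserves the \emph{depth} $d$. On a wing, $t$ denotes whichever of $a,b$ is finite. We assume that on each of the four wings:
\begin{enumerate}[label={\upshape(H\arabic*)}]
\item $E^c$ has the equation $d\theta=\chi(t,\theta)\,dt$, with $\chi$ continuous and positive;
\item there is a smooth $1$-periodic function $\sigma_*$ with $1+\sigma_*'(t)<\chi(t,t+\sigma_*(t))$.
\end{enumerate}
By invariance, $\chi(t+1,\theta+1)=\chi(t,\theta)$, and we use this to extend $\chi$ to all $t$. Condition (H2) says that the center curves cross a $g$-invariant curve in the positive direction. The surgery will turn these four invariant curves into the strong separatrices of a fixed point.

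\begin{prop}\label{p.surgery}
There is a path $(f_\mu)_{\mu\in[0,1]}$ of smooth partially hyperbolic diffeomorphisms with $f_0=f$ and the following properties. Each $f_\mu$ equals $f$ outside an arbitrarily small neighborhood of $c$, and $f_\mu^m(c)=c$. The lift of $f_1^m|_c$ to $\RR$ obtained by continuing $\theta\mapsto\theta+1$ has a hyperbolic fixed point.
\end{prop}

Rescaling $x$ and $y$, we may assume that the chart contains $\{|x|,|y|\leq\lambda^2\}$, and that this set is as close to $c$ as we like.

\subsection{The gluing data}
A \emph{datum} consists of a smooth $\ell$-periodic function $w\geq0$ and, for each wing, a smooth $1$-periodic function $\sigma$, such that
\begin{equation}\label{e.datum}
1+\sigma'(t)-w\big(\theta-t-\sigma(t)\big)<\chi(t,\theta)\qquad\text{for all }t,\theta.
\end{equation}
We write $\sigma^s,\chi^s$ on the stable wings and $\sigma^u,\chi^u$ on the unstable ones. The wing that is meant is always determined by the sign of $x$ or of $y$. Let $G^t$ be the flow of the vector field $w$ on $\RR$.

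By (H2) and compactness, the inequality \eqref{e.datum} with $\sigma=\sigma_*$ and $w=0$ holds when $\theta-t-\sigma_*(t)$ is close to $\ell\ZZ$. So there is a datum $(w_*,\sigma_*)$ with $w_*(0)=0$ and $w_*''(0)>0$: it suffices to take $w_*$ large away from $\ell\ZZ$. We reach it by the following path of data.
\begin{enumerate}[label={\upshape(\arabic*)}]
\item Start from $w=1$ and $\sigma=0$. Increase both functions $\sigma^u$, through constants, to a large $N\in\ell\ZZ$.
\item Increase $w$ to a large constant.
\item Move $\sigma^s$ linearly to $\sigma^s_*$, and $\sigma^u$ linearly to $N+\sigma^u_*$.
\item Move $w$ linearly to $w_*$.
\end{enumerate}
We take $N$ so large that $\min\sigma^u>\max\sigma^s$ during steps (2)--(4).

All the constants below are uniform along this path. Since $w\geq0$, the flow $G^t$ on $\RR/\ell\ZZ$ either is smoothly conjugate to a rotation or has all its invariant measures on double zeros of $w$. So its Lyapunov exponents vanish. By compactness of the path and averaging, there are norms $|\cdot|_*$ on the circle, uniformly comparable to the usual one, in which
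\begin{equation}\label{e.slow}
|DG^t|_*\leq\lambda^{|t|/2}.
\end{equation}

Let $n\in\ell\ZZ$ be large, and let $\delta\in(0,1)$. Fix a smooth function $\kappa_0$ that equals $0$ on $(-\infty,0]$, equals $1$ on $[1,\infty)$, and has positive derivative on $(0,1)$. Put $\kappa(d)=\kappa_0((d-n)/\delta)$. Over each open quadrant of the $(x,y)$-plane define
\begin{align*}
\Omega^\infty(a,b,\alpha)&=b+\sigma^u(b)+n+G^{d-n}\big(\alpha-a-\sigma^s(a)\big),\\
\Omega(a,b,\alpha)&=(1-\kappa(d))\,\alpha+\kappa(d)\,\Omega^\infty(a,b,\alpha).
\end{align*}
As functions of $\alpha$, these are increasing diffeomorphisms of $\RR$ that commute with translation by $\ell$. Adding $1$ to $a$, $b$ and $\alpha$ adds $1$ to their values. Subscripts will denote partial derivatives.

\begin{lemma}\label{l.slopes}
There are $\delta,C_0,c_0>0$, independent of $n$, such that
\[
-C_0\leq\Omega_b\leq\chi^u(b,\Omega)-c_0,\qquad
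-C_0\leq-\Omega_a/\Omega_\alpha\leq\chi^s(a,\alpha)-c_0 .
\]
\end{lemma}

\begin{proof}
For $d\leq n$ both quantities vanish, and $\chi>0$. Using $w\circ G^t=DG^t\cdot w$, we find
\begin{equation}\label{e.deep}
\begin{aligned}
\Omega^\infty_b&=1+(\sigma^u)'(b)-w\big(\Omega^\infty-b-\sigma^u(b)\big),\\
-\Omega^\infty_a/\Omega^\infty_\alpha&=1+(\sigma^s)'(a)-w\big(\alpha-a-\sigma^s(a)\big).
\end{aligned}
\end{equation}
So, by \eqref{e.datum}, $\Omega^\infty$ satisfies the inequalities everywhere. This settles the range $d\geq n+\delta$.

For $n\leq d\leq n+1$, the function $\Omega^\infty-\alpha$, its first derivatives and $1/\Omega_\alpha^\infty$ are bounded independently of $n$. This gives $C_0$ once $\delta$ is chosen. For the upper bounds, write
\begin{align*}
\Omega_a+\chi^s\Omega_\alpha&=(1-\kappa)\chi^s+\kappa\,(\Omega^\infty_a+\chi^s\Omega^\infty_\alpha)+\kappa'\,(\Omega^\infty-\alpha),\\
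\chi^u(b,\Omega)-\Omega_b&=\big[\chi^u(b,\Omega)-\kappa\,\Omega^\infty_b\big]+\kappa'\,(\Omega^\infty-\alpha).
\end{align*}
We must bound both expressions below by a positive constant.

In step (1), $\Omega^\infty-\alpha$ is a nonnegative constant, and this is immediate. In the other steps, $\Omega^\infty-\alpha$ equals $\sigma^u(b)-\sigma^s(a)$ at $d=n$. So it has a uniform positive lower bound for $d$ near $n$. This handles the first expression. In the second, the bracket is bounded. By uniform continuity of $\chi^u$, it has a positive lower bound when $\kappa\notin[\eps,1-\eps]$, for some $\eps>0$ independent of $\delta$. When $\kappa\in[\eps,1-\eps]$, the derivative $\kappa'$ is at least a constant times $1/\delta$. So a small $\delta$ works.
\end{proof}

\subsection{Construction of the maps}
We build a bundle with fiber $\RR$ over the $(x,y)$-plane from three trivial ones. The fiber coordinate is $\alpha$ over $\{x\neq0\}$, it is $\omega$ over $\{y\neq0\}$, and it is $z$ over $\{|xy|<\lambda^{-n-\delta}\}$. The transition maps are
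\begin{equation}\label{e.charts}
\begin{gathered}
\omega=\Omega(a,b,\alpha),\\
z=G^{a-n}\big(\alpha-a-\sigma^s(a)\big)+n,\qquad z=G^{b}\big(\omega-b-\sigma^u(b)\big).
\end{gathered}
\end{equation}
They are compatible, because $\Omega=\Omega^\infty$ on the triple overlap, and they commute with translation by $\ell$. The formulas
\[
\alpha\mapsto\alpha+1,\qquad\omega\mapsto\omega+1,\qquad z\mapsto G^1(z)
\]
agree on the overlaps. They define a smooth bundle map $g_\mu$ over $(x,y)\mapsto(\lambda^{-1}x,\lambda y)$, where $\mu$ is the parameter of the path of data.

Take a partition of unity $\rho_-,\rho_+,\rho_0$ subordinate to the three open sets. We require that, on $\{|xy|\leq\lambda^{-n}\}$, we have $\rho_-=1$ where $|x|\geq\lambda^{-2}$ and $\rho_+=1$ where $|y|\geq\lambda^{-2}$. Then
\[
\theta=\rho_-\alpha+\rho_+\omega+\rho_0z
\]
is a global fiber coordinate, and it equals $\alpha=\omega$ where $|xy|\geq\lambda^{-n}$. In the coordinates $(x,\theta,y)$, the map $g_\mu$ coincides with $g$ outside
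\[
Z=\{|x|<1,\ |y|<1,\ |xy|<\lambda^{-n}\}.
\]
For the initial datum we have $\alpha=\omega=z$, so $g_0=g$.

Pass to the quotient by $\ell\ZZ$, extend $g^{-1}\circ g_\mu$ by the identity, and set $f_\mu=f\circ g^{-1}\circ g_\mu$. Then $f_\mu^m$ equals $f^{-j}\circ g_\mu\circ f^j$ near $f^{-j}(c)$, for $0\leq j<m$, and it equals $g$ elsewhere. These $m$ tubes are disjoint and carry identical pictures. We write the estimates for one of them, and keep the name $g_\mu$ for $f_\mu^m$.

\subsection{Partial hyperbolicity}
We use the cone criterion in the following form. Let $X$ be a set that meets every sufficiently long orbit segment. At each point of $X$, split tangent vectors as $v_1+v_2$, with $v_1$ in a given line, and choose norms such that $|v_1|+|v_2|$ is uniformly comparable to the Riemannian norm. Suppose that, for some $\nu<1$, the derivative $v\mapsto v'$ of the first return to $X$ satisfies
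\begin{equation}\label{e.cone}
|v_2|\leq|v_1|\ \Longrightarrow\ |v_2'|\leq\nu|v_1'|\ \text{ and }\ |v_1|\leq\nu|v_1'|.
\end{equation}
Then there is a dominated splitting $E^{cs}\oplus E^u$ in which $E^u$ is a uniformly expanded line bundle. The cones need not be continuous, since \eqref{e.cone} gives a uniform exponential gap between the two largest singular values \cite{BoGo}.

\begin{lemma}\label{l.PH}
If $n$ is large, every $g_\mu$ is partially hyperbolic.
\end{lemma}

\begin{proof}
\emph{The cones.} Over the compact set $\{x=0,\ 1\leq|y|\leq\lambda\}$, consider the directions tangent to $\{x=0\}$ whose slope $d\theta/db$ lies in $[-C_0,\chi^u-c_0]$. They form a compact set $\mathcal D$. None of them lies in $E^{cs}$, which meets the tangent plane of $\{x=0\}$ along the direction of slope $\chi^u$. In a metric adapted to $g$, choose $R$ such that $|v_{cs}|<\frac R2|v_u|$ on $\mathcal D$.

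We will choose $r\in(0,1)$ small, and then $n$ large. Let
\[
B=\{|x|\leq\lambda^{-n-1},\ |y|\leq r\}\subset Z,\qquad X=(M\setminus Z)\cup B.
\]
An orbit spends a bounded number of consecutive steps in $Z\setminus B$. We use the cone $|v_{cs}|\leq R|v_u|$ on $M\setminus Z$, and the cone $|dx|+|dz|_*\leq|dy|$ on $B$. A single step inside $M\setminus Z$ satisfies \eqref{e.cone}, because the metric is adapted. So does a single step inside $B$, by \eqref{e.slow}.

Three kinds of return remain. The first two start at an \emph{entry point}, where $1\leq|x|<\lambda$, $|y|<\lambda^{-n}$ and $\theta=\alpha$. Along $\{y=0\}$ the kernel of $dy$ is $E^{cs}$. So, for large $n$, a vector in the cone at an entry point satisfies
\begin{equation}\label{e.entry}
|da|+|d\alpha|\leq C|dy|,
\end{equation}
where $C$ does not depend on $r$ or $n$. During the passage through $Z$, each of the components $da$, $d\alpha$, $db$, $d\omega$ is preserved whenever it is defined, while $dy$ is multiplied by $\lambda$ at each step. The passage ends at an \emph{exit point}, where $1\leq|y|<\lambda$, $|x|<\lambda^{-n}$ and $\theta=\omega$.

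\emph{From an entry point to $B$.} The orbit arrives after at least $n$ steps, with $1\leq a-n<2$. There, by \eqref{e.charts}, the derivatives of $z$ with respect to $a$ and $\alpha$ are bounded independently of $n$. By \eqref{e.entry}, the image vector satisfies $|dx|+|dz|_*=O(\lambda^{-n})|dy|$, and $dy$ has grown by a factor of at least $\lambda^n$.

\emph{From an entry point to an exit point, avoiding $B$.} Then $y\neq0$ and $0<d-n\leq2+\log_\lambda(1/r)$. So $\Omega_a$ and $\Omega_\alpha$ are bounded in terms of $r$ alone. By \eqref{e.entry}, $|da|+|d\alpha|=O(\lambda^{-n})|db|$. Therefore
\[
\frac{d\omega}{db}=\Omega_b+\Omega_a\frac{da}{db}+\Omega_\alpha\frac{d\alpha}{db}=\Omega_b+O_r(\lambda^{-n}).
\]
At the exit point we also have $|dx|=O(\lambda^{-n})|dy|$. By Lemma \ref{l.slopes}, the image direction is as close to $\mathcal D$ as we like when $n$ is large. Again $dy$ has grown by a factor of at least $\lambda^n$.

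\emph{From $B$ to an exit point.} The orbit leaves $B$ from a point with $r/\lambda<|y|\leq r$. Differentiating $\omega=b+\sigma^u(b)+G^{-b}(z)$ there gives
\[
\frac{d\omega}{db}=1+(\sigma^u)'(b)-w\big(\omega-b-\sigma^u(b)\big)+DG^{-b}\,\frac{dz}{db}.
\]
In the cone, $dz/db=O(r)$. By \eqref{e.slow}, $DG^{-b}=O(r^{-1/2})$, so the last term is $O(r^{1/2})$. The other terms give the slope in \eqref{e.deep}, which lies in $[-C_0,\chi^u-c_0]$. At the exit point $|dx|=O(r^2)|dy|$, and $dy$ has grown by a factor of at least $1/r$. So the image direction is close to $\mathcal D$ when $r$ is small and $n$ is large.

Thus \eqref{e.cone} holds in every case, and $g_\mu$ has a dominated splitting $E^{cs}\oplus E^u$ with $E^u$ expanded.

\emph{The inverse.} Replace $(a,b,\alpha,\omega,z)$ by $(-b,-a,-\omega,-\alpha,n-G^n(z))$. This puts $g_\mu^{-1}$ and the last two relations of \eqref{e.charts} in the form just treated. The slope $\Omega_b$ is replaced by $-\Omega_a/\Omega_\alpha$, which the second inequality of Lemma \ref{l.slopes} controls. The same argument gives a dominated splitting $E^s\oplus E^{cu}$ with $E^s$ contracted. Setting $E^c=E^{cs}\cap E^{cu}$ finishes the proof.
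\end{proof}

\begin{proof}[Proof of Proposition \ref{p.surgery}]
By Lemma \ref{l.PH}, every $f_\mu$ is partially hyperbolic. The continued lift of $f_\mu^m|_c$ is $G^1$. Keeping $n$ fixed, extend the path by replacing $w_*$ with $w_*-\eps$, for small $\eps>0$. The construction depends continuously on $w$, and partial hyperbolicity is open. The field $w_*-\eps$ has simple zeros, and these are hyperbolic fixed points of $G^1$.
\end{proof}

\section{Twists of both signs. Proof of Theorem \ref{t.B}}\label{s.mixed}

Let $A$ be mixed, and let $A^N$ be a multitwist along $\Gamma$. The notation $f_P$ and $A_P$ now refers to lifts of $N$-th iterates.

\subsection{A coherent example}
We start from the pinching construction of \cite{BGP}. The class $A$ preserves $\Gamma$. On the surface cut along $\Gamma$ it has finite order, so it is represented there by a diffeomorphism $\psi_0$ with $\psi_0^N=\mathrm{id}$. For small $\eps>0$, choose $\psi_0$-invariant hyperbolic metrics on the cut surface, with geodesic boundary components of length $\eps$, that converge to a cusped metric as $\eps\to0$. Glue the boundary components back together.

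Then $A$ has a representative $\psi$ that equals $\psi_0$ outside the $1$-neighborhood of $\Gamma$. Inside this neighborhood, in Fermi coordinates, $\psi$ is an isometry composed with a shear $(\rho,t)\mapsto(\rho,t+\eps j(\rho))$, where the function $j$ does not depend on $\eps$. So, as $\eps\to0$, the lift of $\psi$ to $\HH$ is uniformly $C^2$-close to an isometry on each ball of a given radius. Let $k$ be the induced diffeomorphism of $T^1\Sigma$, and put $f_0=k\circ\phi_1$.

\begin{lemma}\label{l.f0}
For small $\eps$, the map $f_0$ lies in a standard component of $\cC(A)$. Its collapsing map is a homeomorphism, and it satisfies \textup{(i)} of Theorem \ref{t.B}.
\end{lemma}

\begin{proof}
In the homogeneous frame of $T^1\HH$ we have $D\phi_t=\mathrm{diag}(e^{-t},1,e^t)$, and $Dk$ is uniformly close to the identity. So $k$ is transverse, and $k\circ\phi_t$ is partially hyperbolic for every $t\geq1$. Conjugation by the flow joins $k\circ\phi_{2t}$ to $\phi_t\circ k\circ\phi_t$. Hence $f_0$ is in a standard component.

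As $\eps\to0$, the bundles of $f_0$ converge uniformly to those of $\phi_t$. By shadowing in $T^1\HH$, the base points of $\hh(K_P)$ lie within distance $1$ of $P$. On such vectors $f_P$ is close to $\phi_N$, so it has no fixed point. Now apply Proposition \ref{p.criterion} and Lemma \ref{l.all}.
\end{proof}

\subsection{The closed center curve}
Since $\Sigma$ is connected, some component $S$ of the cut surface has twists of both signs on its boundary. Let $m\geq1$ be minimal with $\psi_0^m|_S=\mathrm{id}$. Choose a primitive oriented closed geodesic in the interior of $S$ whose first $m$ images under $\psi_0$ are distinct.\footnote{A geodesic preserved by a nontrivial symmetry is a proper power in the fundamental group of the quotient orbifold. The number of these grows with at most half the exponential rate of all closed geodesics of $S$.} We fix its homotopy class independently of $\eps$, and let $c$ be the corresponding closed orbit.

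\begin{lemma}\label{l.gates}
For small $\eps$, the pair $(f_0,c)$ satisfies the hypotheses of Proposition \ref{p.surgery}.
\end{lemma}

\begin{proof}
The distance from $c$ to $\Gamma$ tends to infinity as $\eps\to0$. So $f_0^m=\phi_m$ on a neighborhood of a lift $\hat c$ of $c$, of size independent of $\eps$. Parametrize this neighborhood by moving along $\hat c$ for time $m\theta$, then along the unstable horocycle flow for time $y$, and then along the stable one for time $x$. This gives \eqref{e.linear} with $\lambda=e^m$.

For the geodesic flow, $\chi=1$ on each wing. On a fixed fundamental domain of a wing, the center bundle of $f_0$ converges to the flow direction as $\eps\to0$. So (H1) holds there, and it holds on the whole wing by invariance.

For (H2), let $\hat c=(\xi_0,\eta_0)$ lie over the piece $P$, and let $F$ be the lift of $f_0^m$ that equals $\phi_m$ near $\hat c$. A positive power of $F$ is $f_P$. So $\partial F$ fixes $\Lambda_P$ and moves each gap in the same direction as $A_P$. Since $c$ is not a boundary curve, both open arcs between $\xi_0$ and $\eta_0$ meet $\Lambda_P$. The translates of any gap accumulate on all of $\Lambda_P$. Hence each of the two arcs contains points that $\partial F$ moves clockwise and points that it moves counterclockwise.

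Consider a lifted stable wing; the unstable ones are symmetric. By Lemma \ref{l.f0}, the equation $\theta'=\chi(t,\theta)$ has unique solutions. They are the forward rays of distinct center leaves that end at $\eta_0$. The other endpoint depends continuously and injectively on the solution, and equivariantly under the stabilizer of $\hat c$. So it identifies the ordered set of solutions monotonically with one of the two arcs. Under this identification $\partial F$ becomes the map that sends $\theta(t)$ to $\theta(t-1)+1$. As $\partial F$ moves points in both directions, some solution satisfies $\theta(t_0+1)>\theta(t_0)+1$.

Take a smooth function $\tilde\chi<\chi$ with the same periodicities as $\chi$ and uniformly close to it. By uniqueness of solutions, the solution of $\theta'=\tilde\chi$ with the same value at $t_0$ still gains more than $1$ on $[t_0,t_0+1]$. After subtracting a suitable positive constant from $\tilde\chi$, it gains exactly $1$. It then has the form $t+\sigma_*(t)$ with $\sigma_*$ periodic, and it satisfies (H2).
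\end{proof}

\begin{proof}[Proof of Theorem \ref{t.B}]
Let $(f_\mu)$ be the path given by Proposition \ref{p.surgery}. It stays in a standard component of $\cC(A)$, and (i) is Lemma \ref{l.f0}. The continuation of $F$ to a lift of $f_1^m$ has a hyperbolic fixed point, which persists under $C^1$-small perturbations. So, for every $f$ near $f_1$, the lift $f_P$ has a fixed point. By Proposition \ref{p.criterion}, no collapsing map of $f$ is injective. By Lemma \ref{l.all}, no foliation is tangent to $E^c$. This is (ii).

Finally, let $f$ be a coherent map in this component. Its collapsing map is a homeomorphism by Lemma \ref{l.all}. By the two halves of Proposition \ref{p.criterion}, $f$ is plaque expansive. So nearby maps have center foliations \cite[Theorem 7.1]{HPS}, and they are coherent by Lemma \ref{l.all}. The coherent maps thus form a nonempty, proper, open subset of a connected set, and such a subset is not closed.
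\end{proof}

\section{Pseudo-Anosov pieces. Proof of Theorem \ref{t.A}}\label{s.pA}

Assume now that a power of $A$ is pseudo-Anosov on a subsurface. The first paragraph of the next proof is the fixed point argument that gives incoherence in \cite{BGHP}.

\begin{lemma}\label{l.rectangle}
For every $f\in\cC(A)$ there is $p\in\hM$ such that neither $I^-(p)$ nor $I^+(p)$ is a point.
\end{lemma}

\begin{proof}
Let $X^\pm\subset M$ be the projection of the set where $I^\pm$ is not a point. Choose a nonsingular interior periodic point of the pseudo-Anosov piece. Take a lift of a power that fixes a lift of this point and its four half-leaves, and let $F$ be the corresponding lift of an iterate of $f$. The unstable leaf of the point is a quasigeodesic on which the surface map acts as a dilation, and its endpoints $\xi,\eta$ are attracting fixed points of $\partial F$ (see \cite{HT}). The center leaf $\hh(\xi,\eta)$ is invariant and projects to within bounded distance of this quasigeodesic. So $F$ pushes the points near each end of the leaf toward that end, and it has a fixed point $p$ on the leaf. By Lemma \ref{l.fixed}, the arc $I^+(p)\ni\eta$ is repelling, so it is not $\{\eta\}$. Thus $X^+\neq\emptyset$. The stable leaf gives $X^-\neq\emptyset$ in the same way.

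By Lemma \ref{l.arcs} and Theorem \ref{t.BFP}(c), $X^-$ is saturated by unstable leaves and by forward rays of center leaves. Likewise, $X^+$ is saturated by stable leaves and backward rays, so it contains a disc $D$ tangent to $E^{cs}$.

Move a point of $X^-$ along its unstable leaf until it lies on the image of an orbit whose forward half is dense in $M$. This is possible because the forward endpoints of such orbits are dense in $S^1$. As $h$ is surjective, $X^-$ is then dense. So one of its unstable leaves crosses $D$, and $X^-\cap X^+\neq\emptyset$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.A}]
Corollary \ref{c.onesided} shows that (i) implies (ii). Statement (ii) implies (iii) and (iv), the branching locus being empty. It remains to show that (iii) and (iv) both fail when $A$ is not one-sided.

If $A$ is mixed, take the path of Theorem \ref{t.B}. The map $f_1$ is not coherent. The branching locus is empty for $f_0$ and nonempty for $f_1$.

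Otherwise, let $k$ be a transverse diffeomorphism that induces $A$, and consider the path $f_t=\phi_t\circ k\circ\phi_t$ for large $t$. By Lemmas \ref{l.rectangle} and \ref{l.all}, $f_t$ is not coherent. Fix $t$. By Lemma \ref{l.rectangle}, there are two orbits with four distinct endpoints whose images meet in $\hM$. These two orbits are at positive distance from each other in $T^1\HH$, and this remains true if either of them is reversed. By Theorem \ref{t.BFP}(b), their images for $f_{t'}$ are disjoint when $t'$ is large. So the branching locus is not constant along the path.
\end{proof}

\end{document}
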